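\documentclass[11pt]{article}
\usepackage{amsfonts, amsmath, amssymb, amsthm}

\def\RR{{\mathbb R}}
\def\EE{{\mathbb E}}
\def\Var{\operatorname{Var}}
\def\Cov{\operatorname{Cov}}
\def\tr{\operatorname{tr}}
\def\Id{\operatorname{Id}}
\def\LL{{\mathcal L}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{Half-spaces nearly determine the isoperimetry\\ of small sets in convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We ask how the surface area of a set under a log-concave probability measure
depends on the size of the set, uniformly in the dimension. Fix $0<a<1/2$. If each half-space
of measure $x\le 1/2$ has surface area at least $x\log^a(1/x)$, then so does every set, up to
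a constant and a power of $\log\log(1/x)$. The endpoints $a=0$ and $a=1/2$ are the recently
proved conjectures of Kannan, Lov\'asz and Simonovits and of Bizeul.
\end{abstract}

\section{Introduction}

Under a Gaussian measure, no set has a smaller boundary than a half-space of the same size.
For a general log-concave probability measure $\mu$ on $\RR^n$, such as the uniform measure on
a convex body, one may hope that half-spaces are still close to optimal. Here the boundary is
measured by $\mu^+(S)=\liminf_{h\to0^+}\mu(S_h\setminus S)/h$, with $S_h$ the Euclidean
$h$-neighborhood of $S$.

Dyer and Frieze \cite{DF} and Lov\'asz and Simonovits \cite{LS} bounded $\mu^+(S)$ by means of
the diameter of the support. Montenegro \cite{Mon} found the exact dependence of their bound on
$\mu(S)$, and asked for bounds that keep track of set size but use a finer parameter than the
diameter. We take as the parameter the behavior of the half-spaces themselves.

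\begin{theorem}\label{thm:main}
Let $0<a<1/2$ and $\kappa>0$, and let $\mu$ be a probability measure on $\RR^n$ with a
log-concave density. Suppose that
$\mu^+(H)\ge\kappa\,\mu(H)\log^a(1/\mu(H))$ for every half-space $H$ with $0<\mu(H)\le1/2$.
Then every Borel set $S$ with $0<x=\mu(S)\le 1/2$ satisfies
$$
\mu^+(S)\ \ge\ c_a\,\kappa\;\frac{x\,\log^a(1/x)}{\big(\log\log(e^e/x)\big)^6}\ ,
$$
where $c_a>0$ depends only on $a$.
\end{theorem}

Thus the power of $\log(1/x)$ in a dimension free isoperimetric inequality, in the range
$(0,1/2)$, can be read off from the one dimensional marginals. The theorem follows from a
comparison of moments. For a random vector $U$ and $q\ge2$ put
$$
\sigma(q)=\sup_{|\theta|=1}\|\ip{U-\EE U}{\theta}\|_q\ ,\qquad
R(q)=\sup_{h\ \text{$1$-Lipschitz}}\|h(U)-\EE h(U)\|_q\ .
$$
Clearly $\sigma(q)\le R(q)$.

\begin{theorem}\label{thm:moments}
Let $1/2<\gamma_0\le\gamma_1<1$. Let $w$ be a positive function on $[2,\infty)$ with
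$w(q)/q^{\gamma_0}$ non-decreasing and $w(q)/q^{\gamma_1}$ non-increasing. If $U$ is log-concave
and $\sigma(q)\le w(q)$ for all $q\ge2$, then
$$
R(q)\le C(\gamma_0,\gamma_1)\,w(q)\,\log^6q\qquad\text{for all }q\ge2 .
$$
\end{theorem}

For example, let $1<\alpha<2$ and suppose that $\sigma(q)\le q^{1/\alpha}$ for all $q$, which is
the usual $\psi_\alpha$ condition on the marginals. Then every $1$-Lipschitz function satisfies
$$
\Pr\big(|h(U)-\EE h(U)|\ge t\big)\le 2\exp\big(-c_\alpha t^\alpha/\log^{6\alpha}(2+t)\big) .
$$

The closest earlier results are the two endpoints, and neither has a logarithmic loss. The case
$a=0$ is the conjecture of Kannan, Lov\'asz and Simonovits \cite{KLS}, proved in 2026 by Song and
Zhang \cite{SZ} and Bizeul, Klartag and Lehec \cite{BKL}; see also \cite{BK}. We use their
theorem. By itself it gives only $\mu^+(S)\ge c\kappa x$, whatever the value of $a$. The case
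$a=1/2$ is Bizeul's conjecture \cite{Biz} on subgaussian measures, proved in \cite{OAI}. It does
not apply when $a<1/2$, and we do not use it. As far as we know, no dimension free bound better
than $c\kappa x$ was available between the endpoints.

The inequality $R(q)\le C\sigma(q)$, for all log-concave vectors, is the Euclidean case of the
concentration conjecture of Lata\l{}a and Wojtaszczyk \cite{LW}. We fall short of it in two ways:
there is a factor $\log^6q$, and $\sigma$ is replaced by a regular majorant. Other known bounds
either depend on the dimension, as does the bound $R(q)\le C(n^{1/4}\sqrt q+q)$ of Lee and
Vempala \cite{LV} for isotropic vectors, or concern norms rather than all Lipschitz functions
\cite{Pao,Zha}.

The proof studies a hypothetical counterexample through a density $\rho_*$ that is extremal for
a variational problem. Since linear functions are far from extremal, the potential of $\mu$ must
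be nearly flat in the direction $\nabla\log\rho_*$, and it remains so for a long time under the
diffusion associated with $\mu$. On the other hand, we show that adding enough Gaussian noise
decouples this direction from the position. This is a contradiction, because no fixed direction
is flat on average.

Several ingredients are borrowed. The variational problem is modeled on the inequalities of
Lata\l{}a and Oleszkiewicz \cite{LO}, and the use of its second variation goes back to Rothaus
\cite{Rot}. Conditioning on the driving noise is in the spirit of Eldan's stochastic localization
\cite{Eld} and of Lehec's entropy formula \cite{Leh}. The operators $Q_r$ below were studied by
Klartag and Putterman \cite{KP}.

Section \ref{sec:proof} reduces both theorems to two estimates, which are established in Sections
\ref{sec:curvature} and \ref{sec:divergence}. Section \ref{sec:uniform} treats the uniform measure
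on a convex body.

\section{The Proof}\label{sec:proof}

A measure has \emph{Poincar\'e constant} at most $C$ if $\Var h\le C\,\EE|\nabla h|^2$ for all
$h$. Summing over coordinates extends this to vector valued $h$. For matrices and tensors,
$|\cdot|$ always denotes the Hilbert--Schmidt norm. We write $G$ for a standard Gaussian vector
independent of everything else. Two known theorems are needed, both with absolute constants.

\begin{theorem}[\cite{BKL,SZ}]\label{thm:kls}
A log-concave vector has Poincar\'e constant at most $C\sigma(2)^2$. Consequently
$R(q)\le Cq\,\sigma(2)$.
\end{theorem}

\begin{theorem}[E.~Milman \cite{Mil09,Mil10}]\label{thm:milman}
If $\mu$ is log-concave, $x=\mu(S)\le1/2$ and $q=\max\{2,\log(1/x)\}$, then
$\mu^+(S)\ge c\,x\,q/R(q)$.
\end{theorem}

We first reduce the problem to a statement about a single large moment.

\begin{theorem}\label{thm:scale}
Let $1/2<\gamma_0\le\gamma_2<1$. There is $p_0=p_0(\gamma_0,\gamma_2)$ such that for $p\ge p_0$
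no bounded, centered, log-concave vector $U$, in any dimension, satisfies
\begin{equation}\label{eqn:counter}
R(p)=\sqrt p,\qquad \sigma(p)\le\frac{\sqrt p}{\log^6p},\qquad
R(q)\le\sqrt p\,\max\Big\{\Big(\frac qp\Big)^{\gamma_0},\Big(\frac qp\Big)^{\gamma_2}\Big\}
\quad(q\ge2).
\end{equation}
\end{theorem}

\begin{proof}[Proof of Theorems \ref{thm:moments} and \ref{thm:main}]
Conditioning $U$ on a large ball multiplies $\sigma$ by at most $4$, so by approximation we may
take $U$ bounded and centered. Then $R(q)/(w(q)\log^6q)$ attains its maximum $A$ at some
$p\ge2$. Suppose that $A\ge1$, and rescale $U$ so that $R(p)=\sqrt p$. Since
$\log q/\log p\le(q/p)^{1/\log p}$ for $q\ge p$, the conditions (\ref{eqn:counter}) hold with
$\gamma_2=(1+\gamma_1)/2$ as soon as $p$ is large. Hence $p$ is bounded in terms of
$\gamma_0,\gamma_1$. Theorem \ref{thm:kls} gives $A\le Cp$, which proves Theorem
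\ref{thm:moments}.

In Theorem \ref{thm:main}, fix a unit vector $\theta$ and let
$u(t)=-\log\mu\{\ip{\cdot}{\theta}\ge t\}$. Beyond the median the hypothesis reads
$u'\ge\kappa u^a$. Integrating gives $\sigma(q)\le Cq^{1-a}/\kappa$. Now apply Theorem
\ref{thm:moments} and then Theorem \ref{thm:milman}.
\end{proof}

From now until the end of Section \ref{sec:divergence}, $U$ satisfies (\ref{eqn:counter}) and $p$
is large. Constants depend only on $\gamma_0,\gamma_2$, and $o(\cdot)$ refers to $p\to\infty$,
uniformly in $U$ and $n$. Put $s=1/\log p$, and let $\mu=e^{-V}dx$ be the law of $U+\sqrt s\,G$.
Then $V$ is smooth, its derivatives of order at least two are bounded, and
$0\preceq\nabla^2V\preceq\Id/s$. Moreover $x-s\nabla V(x)$ and $s\Id-s^2\nabla^2V(x)$ are the mean
and the covariance of $U$ given $U+\sqrt sG=x$. As $\sigma(2)^2\le R(2)^2=o(s)$, this and Theorem
\ref{thm:kls} show that
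\begin{equation}\label{eqn:mu}
s\int\nabla^2V\,d\mu\succeq\tfrac12\Id\ ,\qquad
\text{$\mu$ has Poincar\'e constant at most $2s$.}
\end{equation}

By a \emph{density} we mean a probability density $\rho$ with respect to $\mu$. Its \emph{score}
is $\nabla\log\rho$, and we put $H(\rho)=\int\rho\log\rho\,d\mu$ and
$I(\rho)=\int|\nabla\log\rho|^2\rho\,d\mu$. The \emph{diffusion} is
$dX=-\nabla V(X)\,dt+\sqrt2\,dW$. It has generator $L=\Delta-\nabla V\cdot\nabla$ and semigroup
$P_t$. Two solutions driven by the same $W$ never move apart. We use the following standard
consequences of the convexity of $V$ \cite{BGL}:
\begin{gather}
|\nabla P_th|\le P_t|\nabla h|,\qquad
2t|\nabla P_th|^2\le P_th^2-(P_th)^2\le2tP_t|\nabla h|^2, \label{eqn:gradient}\\
P_th(x)^2\le P_th^2(y)\,e^{|x-y|^2/2t}. \label{eqn:harnack}
\end{gather}
If $\rho_t$ is the density of the diffusion at time $t$, then $\frac d{dt}H(\rho_t)=-I(\rho_t)$
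and $I(\rho_t)$ is non-increasing.

For a constant $M$, fixed in the next proof, define
$$
J(\rho)=I(\rho)+Mp\int\rho^{1-1/p}d\mu\ ,\qquad d(\rho)=J(\rho)-\inf J\ .
$$

\begin{lemma}\label{lem:extremal}
There are constants $M,\,c_0>0$ and $T_1\ge1$ for which $J$ has a minimizer $\rho_*=e^f$ with the
following properties, where $\nu=\rho_*\mu$ and $\xi=\nabla f$.
\begin{enumerate}
\item[(a)] $\nu$ has Poincar\'e constant at most $C$.
\item[(b)] $I(\rho_*)\le Cp$, \ $\EE_\nu f^2\le Cp^2$, \ and \
$\EE_\nu\min\{1,|\xi|^2/p\}\ge4c_0$.
\item[(c)] $I(P_{T_1}\rho_*)\le C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $R_\mu$ be the function $R$ of the measure $\mu$. Gaussian concentration gives
$R_\mu(q)\le R(q)+C\sqrt{sq}$. Conversely, the law of $U$ given $U+\sqrt sG=x$ is more log-concave
than a Gaussian of variance $s$. So for $1$-Lipschitz $h$, the conditional mean of $h(U)$ is a
$1$-Lipschitz function of $x$, and it is within $C\sqrt{sp}$ of $h(U)$ in $L^p$. Hence there is a
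$1$-Lipschitz $h$ with $\int h\,d\mu=0$ and $\|h\|_{L^p(\mu)}\ge\sqrt p/2$.

The Paley--Zygmund and Markov inequalities give $\mu\{|h|\ge\sqrt p/4\}\ge e^{-Cp}$ and
$\mu\{|h|\ge\sqrt p/8\}\le e^{-c_1p}$. Cut $[\sqrt p/8,\sqrt p/4]$ into $\lfloor p\rfloor$ equal
intervals. For one of them, say $[t,t']$, we have $\mu\{|h|\ge t'\}\ge c\,\mu\{|h|\ge t\}$. The
density $\rho$ proportional to $\min\{(|h|-t)_+,t'-t\}^2$ has $I(\rho)\le Cp$, and
$\int\rho^{1-1/p}d\mu\le e^{-c_1}$ by H\"older's inequality. Choose $M$ so large that
$\inf J\le Mp\,e^{-c_1/2}$. Since $\nabla V(x)-x/s$ and $\nabla^2V$ are bounded, $H^1(\mu)$ embeds
compactly in $L^2(\mu)$. So a minimizer $\rho_*=u^2$ exists, with $0\le u\in H^1(\mu)$.

Let $\lambda p\ge4$, $\mu(S)\le e^{-\lambda p}$ and $g\ge0$. We claim that
\begin{equation}\label{eqn:small}
\int_Sg\,d\mu\le\frac{C\max\{\lambda^{-1/2},\lambda^{\gamma_2-1}\}}{\sqrt p}\int|\nabla g|\,d\mu
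+e^{-\lambda p/2}\int g\,d\mu\ .
\end{equation}
Indeed, for $t\ge e^{\lambda p/2}\int g\,d\mu$ the set $\{g>t\}$ has measure at most
$e^{-\lambda p/2}$. Apply Theorem \ref{thm:milman} to these sets and use the coarea formula.

From $\EE_\nu e^{-f/p}\le e^{-c_1/2}$ we get $\nu\{f\ge c_1p/4\}\ge c$. Then (\ref{eqn:small})
with $g=\rho_*$ gives $\EE_\nu|\xi|\ge c\sqrt p$. Together with $I(\rho_*)\le Mp$, this yields the
last bound in (b).

Let $\phi$ be bounded with $\EE_\nu|\nabla\phi|^2<\infty$. The first variation of $J$ along the
normalization of $u(1+\varepsilon\phi^2)$ gives
$$
4\int\ip{\nabla u}{\nabla(u\phi^2)}\,d\mu+M(p-1)\,\EE_\nu e^{-f/p}\phi^2=\Lambda\,\EE_\nu\phi^2
$$
with $\Lambda\le J(\rho_*)\le Mp$. Hence
$\int|\nabla(u\phi)|^2d\mu\le\EE_\nu|\nabla\phi|^2+Mp\,\EE_\nu\phi^2$. Take $g=u^2\phi^2$ in
(\ref{eqn:small}). For a large constant $\lambda$ we obtain
\begin{equation}\label{eqn:high}
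\EE_\nu[\phi^2;\,f>\lambda p]\le\tfrac14\EE_\nu\phi^2+\EE_\nu|\nabla\phi|^2 .
\end{equation}
If $\EE_\nu\phi=0$, the second variation of $J$ along $\rho_*(1+\varepsilon\phi)$ gives
$\frac M2(1-\frac1p)\,\EE_\nu e^{-f/p}\phi^2\le\EE_\nu|\nabla\phi|^2$. This controls $\phi^2$ on
$\{f\le\lambda p\}$, and with (\ref{eqn:high}) it proves (a). Applying (a) to truncations of $f$
gives $\Var_\nu f\le Cp$. Taking $\phi=1$ in (\ref{eqn:high}) then shows that
$0\le\EE_\nu f\le Cp$, which completes (b).

For (c), suppose that $q\ge3$, $0\le h\le e^q$ and $\int h\,d\mu\le1$, and put
$t=1000R_\mu(q)^2/q$. The set $\{P_th\le2\}$ has measure at least $1/2$. So outside a set of
measure $e^{-2q}$ the distance to it is at most $3e^2R_\mu(q)$, and there (\ref{eqn:harnack})
gives $P_th\le e^{3q/4}$. Thus $P_th$ is the sum of a function bounded by $e^{3q/4}$ and a
remainder that is bounded by $e^q$ and has integral at most $e^{-q}$.

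Start from $h=\rho_*1_{f\le q_0}$, where $q_0=2\max\{p,\EE_\nu f\}$, and repeat this with
$q_j=(3/4)^jq_0$ until $q_j<3$. There are $O(\log p)$ steps, and they take total time
$$
T\le C\sum_j\big((q_j/p)^{2\gamma_0-1}+s\big)\le C .
$$
Now $P_T\rho_*$ is the sum of the evolved remainders, a function bounded by $e^3$, and
$P_T(\rho_*1_{f>q_0})$. Call these pieces $h_i$, and give them the weights $w_i=e^{-q_j}$, $1/3$
and $1/3$ respectively. By convexity, $H(P_T\rho_*)\le\sum_i\int h_i\log(h_i/w_i)\,d\mu$. This is
at most $C$, since $\EE_\nu[f;\,f>q_0]\le4\Var_\nu f/q_0\le C$. Finally
$I(P_{T+1}\rho_*)\le H(P_T\rho_*)$.
\end{proof}

Next we add Gaussian noise. If $X\sim\mu$, let $\mu_r=e^{-V_r}dy$ be the law of $X+\sqrt rG$, and
let $\mu_{r,y}$ be the law of $X$ given $X+\sqrt rG=y$. Then $0\preceq\nabla^2V_r\preceq\Id/s$,
and $\mu_{r,y}$ has Poincar\'e constant at most $r$. Put
$$
Q_rh(y)=\int h\,d\mu_{r,y}\ ,\qquad
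\delta_r\Theta=\ip{\nabla V_r}{\Theta}-\operatorname{div}\Theta\ .
$$
To \emph{resample} a point $x$ at level $r$ is to replace it by a sample from
$\mu_{r,\,x+\sqrt rG}$. We follow one chain throughout. The point $X_0$ has law $\nu$, and $X_1$
is obtained from it by running the diffusion for time $T_1$. Then $Y_r=X_1+\sqrt rG$, and
$X^{(r)}$ is drawn from $\mu_{r,Y_r}$. Put $T_2=(\log p)^{17/4}$, and let $\pi$ be the nearest
point projection onto the unit ball.

The first estimate produces a slowly varying direction $F$ along which $V$ has little curvature,
even after resampling, a long run of the diffusion, and an arbitrary displacement of order
$\sqrt p$.

\begin{theorem}\label{thm:curvature}
There are a constant $\tau>0$, a smooth map $F:\RR^n\to\RR^n$ and a continuous field of matrices
$0\preceq K(x)\preceq\Id$ with the following properties. The map $F$ is $C/\sqrt p$-Lipschitz, and
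$$
|F|\le1,\qquad|\nabla F|\le C,\qquad\EE|F(X_0)|^2\ge c_0,\qquad\int K\,d\mu\succeq\tfrac12\Id .
$$
Moreover, let
$$
\varphi_0(x,v)=\sup_z\Big\{\ip{K(x+z)\pi v}{\pi v}-\frac{|z|}{\tau^2\sqrt p}\Big\},\qquad
\varphi(\cdot,v)=P_{T_2}\varphi_0(\cdot,v).
$$
Then $\EE\,\varphi(X^{(r_0)},F(X_0))\le c_0/10+o(1)$ for each fixed $r_0$.
\end{theorem}

The second estimate bounds the divergence of a test field. A direct integration by parts would
cost a factor $I(\rho_*)^{1/2}\approx\sqrt p$. The point is that noise removes this factor very
quickly. The operator $\delta_r$ acts on the variable $y$ only.

\begin{theorem}\label{thm:divergence}
Let $r\ge C$. Let $\Theta(y,v)\in\RR^n$ be smooth, and bounded together with each of its
derivatives on $\{|v|\le1\}$. Suppose that, at the point $(Y_r,F(X_0))$,
$$
\EE|\nabla_y^k\Theta|^2\le A^2\,((k+1)!)^2\,r^{-k}\quad(k\ge0),\qquad\EE|\nabla_v\Theta|^2\le B^2 .
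$$
Then
$$
\big|\EE\,\delta_r\Theta(Y_r,F(X_0))\big|\le C\Big(B+A+A\sqrt p\;e^{-c\sqrt r}\Big).
$$
\end{theorem}

Our test fields come from $Q_r$. Lemma \ref{lem:appell} below shows that for bounded vector valued
$h$ and $k\ge1$,
\begin{equation}\label{eqn:appell}
|\nabla^kQ_rh(y)|^2\le(k!)^2\,r^{-k}\,\Var_{\mu_{r,y}}h\ .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:scale}]
Write $F$ for $F(X_0)$. The function $\varphi_0$ takes values in $[0,1]$, and it is
$C/\sqrt p$-Lipschitz in $x$ and $2$-Lipschitz in $v$. Mollifying in $v$ changes it by an
arbitrarily small amount, so we treat it as smooth in $v$. By (\ref{eqn:gradient}),
$|\nabla_x\varphi|\le C/\sqrt p$ and $|\nabla_x\nabla_v\varphi|^2\le2/T_2$.

Let $\psi(r)=\EE\,\varphi(X^{(r)},F)=\EE\,Q_r\varphi(Y_r,F)$. As $Q_r\varphi$ is a ratio of two
solutions of the heat equation,
$\partial_rQ_r\varphi=\frac12\Delta Q_r\varphi-\ip{\nabla V_r}{\nabla Q_r\varphi}$. Therefore
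$$
\psi'(r)=-\EE\,\delta_r\Theta(Y_r,F),\qquad\text{where }\Theta=\nabla_yQ_r\varphi .
$$
Apply (\ref{eqn:appell}) to $\varphi$ and to $\nabla_v\varphi$, and use the Poincar\'e inequality
of $\mu_{r,y}$. This shows that Theorem \ref{thm:divergence} applies with $A=C/\sqrt p$ and
$B=C/\sqrt{T_2}$, so
$$
|\psi'(r)|\le C\big(T_2^{-1/2}+p^{-1/2}+e^{-c\sqrt r}\big).
$$
Choose a constant $r_0$ so large that the last term integrates to at most $c_0/10$ over
$[r_0,\infty)$. Choose $r_1=C\log^2p$ so that $\sqrt p\,e^{-c\sqrt{r_1}}\le1$. Then
$r_1=o(\sqrt{T_2})$, and Theorem \ref{thm:curvature} gives $\psi(r_1)\le c_0/5+o(1)$.

Let $X'=X^{(r_1)}$, and define a field $\omega$ of positive semidefinite matrices by
$\omega(x)\,\mu(dx)=\EE[FF^T;\,X'\in dx]$. It is smooth, being a Gaussian convolution. Taking
$z=0$ in the definition of $\varphi_0$, we have shown that
\begin{equation}\label{eqn:upper}
\int\tr(\omega\,P_{T_2}K)\,d\mu\le c_0/5+o(1).
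\end{equation}

We now show that $\omega$ is nearly constant. Let $S_1,\dots,S_n$ be smooth, compactly supported
fields of symmetric matrices. Put $j(x,v)=(\ip{S_i(x)v}{v})_{i\le n}$ and $\Theta=Q_{r_1}j$.
Divergence commutes with convolution, so $\delta_{r_1}\Theta=Q_{r_1}\delta_0j$. By
(\ref{eqn:appell}) and $|F|\le1$, Theorem \ref{thm:divergence} applies with
$A^2=B^2=4\sum_i\EE|S_i(X')F|^2$. It gives
\begin{equation}\label{eqn:bures}
\sum_i\int\tr(S_i\,\partial_i\omega)\,d\mu\le C\Big(\sum_i\int\tr(\omega S_i^2)\,d\mu\Big)^{1/2}.
\end{equation}
Let $\Sigma=(\omega+(s/n)\Id)^{1/2}$, and let $S_i$ solve
$\Sigma S_i+S_i\Sigma=2\,\partial_i\Sigma$. In an eigenbasis of $\Sigma$ one finds
$\tr(S_i\,\partial_i\omega)=2|\partial_i\Sigma|^2$ and
$\tr(\omega S_i^2)\le2|\partial_i\Sigma|^2$. Multiply these $S_i$ by cutoff functions increasing
to $1$. Then (\ref{eqn:bures}) yields $\int|\nabla\Sigma|^2d\mu\le C$.

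By (\ref{eqn:mu}), $\Sigma$ is within $o(1)$ of its mean $\bar\Sigma$ in $L^2(\mu)$. Hence
$$
\int\tr(\omega\,P_{T_2}K)\,d\mu=\tr\Big(\bar\Sigma^2\int K\,d\mu\Big)+o(1)
\ge\tfrac12\,\EE|F|^2-o(1)\ge c_0/2-o(1).
$$
This contradicts (\ref{eqn:upper}).
\end{proof}

\section{Bounding the Curvature}\label{sec:curvature}

We realize the two kinds of step in our chain by random contractions, run backwards in time.

A \emph{diffusion step} of length $T$ is the flow map of the diffusion from time $-T$ to time $0$,
with one Brownian motion for all starting points. A \emph{resampling step} of length $r$ is the
map $x\mapsto\Psi_r(x+\sqrt rG)$. Here $\Psi_r$ is the flow map from time $-r$ to time $0$ of
$dY=-\nabla V_{|t|}(Y)\,dt+dW$. This equation is the time reversal of Brownian motion started from
$\mu$, so $\Psi_r(y)$ has law $\mu_{r,y}$. Both kinds of map are $1$-Lipschitz, by convexity, and
both define Markov kernels that are reversible for $\mu$.

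Let $\Phi$ be a composition of independent steps, each new step being composed on the inside. Take
$X'\sim\mu$ independent of $\Phi$, and weight the joint law by $\rho_*(\Phi(X'))$. In this section
$\EE$ refers to the weighted law and $\EE_0$ to the unweighted one. Under the weighted law
$X_0=\Phi(X')$ has law $\nu$, and $X'$ is distributed as the result of applying the steps to $X_0$
in order. Given $\Phi$, the point $X'$ has density and score
$$
\rho^\Phi=\frac{\rho_*\circ\Phi}Z,\quad Z=\int\rho_*\circ\Phi\,d\mu,
\qquad\qquad g=\nabla\Phi(X')^T\xi(X_0).
$$
Put
$$
N=\EE\log Z,\qquad\LL=I(\rho_*)-\EE|g|^2,\qquad m=\EE[\,g\mid\Phi\,].
$$
As the last step is lengthened, $g$ solves $\dot g=-\nabla^2V\,g$ along the path of the diffusion.
In a resampling step it solves $\dot g=-\nabla^2V_r\,g$ along the Brownian path. So $\LL$ is
non-decreasing, with derivative $2\EE\ip{\nabla^2Vg}g$ or $2\EE\ip{\nabla^2V_r\,g}g$. By
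Cauchy--Schwarz, over steps of total length $T$,
\begin{equation}\label{eqn:rotation}
\EE|g_{\rm end}-g_{\rm start}|^2\le\frac Ts\,(\LL_{\rm end}-\LL_{\rm start}).
\end{equation}
The same construction applies to any density $\rho$ in place of $\rho_*$. Differentiating under
the expectation shows that the score $\xi_T$ of $P_T\rho$ is the conditional mean of $g$ given the
endpoint $X_T$ of the diffusion. Consequently
\begin{equation}\label{eqn:score}
\EE|\xi_T(X_T)-g|^2+2\int_0^T\EE\ip{\nabla^2V\,\xi_t}{\xi_t}(X_t)\,dt\le I(\rho)-I(P_T\rho).
\end{equation}

Minimality of $\rho_*$ means that $I$ cannot drop unless the entropy drops as well.

\begin{lemma}\label{lem:deficit}
We have $\LL+\EE\,d(\rho^\Phi)\le C(N+1)$. Also, for every density $\rho$,
$$
I(\rho)-I(P_T\rho)\le d(\rho)+C\,(T\,I(\rho)+1).
$$
\end{lemma}

\begin{proof}
Suppose that random variables $f_0,f_1$ satisfy $\EE e^{-f_1}\le1$ and $\EE e^{f_1-f_0}\le1$.
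Separating the event $f_1<-p$ gives
$$
p\,\EE\big(e^{-f_1/p}-e^{-f_0/p}\big)\le e\,\EE(f_0-f_1)_++pe^{1-p}\le C\,(\EE(f_0-f_1)+1).
$$
For the first claim take $f_0=f(X_0)$ and $f_1=f_0-\log Z=\log\rho^\Phi(X')$. For the second, start
the diffusion from $\rho\mu$ and take $f_0=\log\rho(X_0)$ and $f_1=\log P_T\rho(X_T)$. Then
$\EE(f_0-f_1)\le T\,I(\rho)$, and $d(P_T\rho)\ge0$ gives the claim.
\end{proof}

The next lemma is where we use the smallness of $\sigma(p)$.

\begin{lemma}\label{lem:survival}
Fix $r_0$. Let $\Phi$ consist of at most one resampling step, of length $r_0$, and of diffusion
steps of total length at most $2T_2$. Then
$$
\EE\,d(\rho^\Phi)+\EE|g-\xi(X_0)|^2=o(p).
$$
\end{lemma}

\begin{proof}
The argument uses only the bounds $d(\rho_*)\le1$, $I(\rho_*)\le Cp$ and $\EE_\nu f_+^2\le Cp^2$,
and its conclusion passes to limits of $\sqrt{\rho_*}$ in $H^1(\mu)$. So we may assume that
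$\rho_*$ is smooth, positive, and constant outside a compact set. This justifies the use of
It\^o's formula for the flows \cite{Kun}. Put $\varepsilon=p/\log^{10}p$, so that
$\varepsilon\ge\max\{1,\sigma(p)^2/s^2\}$.

\emph{The mean score.} Borell's lemma gives $\sigma(q)\le C(q/p)\sigma(p)$ for $q\ge p$. Hence
$\EE\exp(cp\ip U\theta/\sigma(p))\le e^{Cp}$ for unit vectors $\theta$. Since $x-s\nabla V(x)$ is a
conditional mean of $U$, the entropy inequality gives, for every density $\rho$,
\begin{equation}\label{eqn:bary}
\Big|\int(x-s\nabla V)\,\rho\,d\mu\Big|\le C\sigma(p)\,(1+H(\rho)/p).
\end{equation}
Let $b_t$ and $m_t$ be the means of $x$ and of $\nabla V$ under $(P_t\rho^\Phi)\mu$. Then
$\dot b_t=-m_t$. Integration by parts shows that $m_t$ is also the mean score, so $m_0=m$.
Comparing $b_t-sm_t$ at the times $0$ and $s$ gives
$$
s|m|\le C\sigma(p)\,(1+H(\rho^\Phi)/p)+2s\sup_{t\le s}|m_t-m_0| .
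$$
We have $\EE H(\rho^\Phi)^2\le\EE(f(X_0)-\log Z)_+^2\le Cp^2$, because $\EE Z^{-1}\le1$. Apply
(\ref{eqn:rotation}) conditionally on $\Phi$ to bound the last term. For every $\Phi$ we get
\begin{equation}\label{eqn:mean}
\EE|m|^2\le C\varepsilon+C(\LL^+-\LL),
\end{equation}
where $\LL^+$ is the value of $\LL$ after one more diffusion step of length $s$.

\emph{Diffusion steps.} Append to any $\Phi$ a diffusion step of length $T$. Under $\EE_0$, the
process $Z$ is a martingale in $T$, with $dZ=\sqrt2\,Z\ip m{dW}$. Thus $N'(T)=\EE|m|^2$. By
(\ref{eqn:mean}) and Lemma \ref{lem:deficit},
$$
N(T)\le N(0)+CT\varepsilon+Cs\,\LL(T+s)\le N(0)+C(T+1)\varepsilon+Cs\,N(T+s).
$$
Here $Cs\le1/2$, and $N$ grows at most linearly since $N'\le I(\rho_*)$. Iteration therefore gives
\begin{equation}\label{eqn:diffusion}
N(T)\le2N(0)+C(T+1)\varepsilon .
\end{equation}
Taking $T=s$ and returning to (\ref{eqn:mean}), we find that for every $\Phi$,
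\begin{equation}\label{eqn:mean2}
\EE|m|^2\le C(\varepsilon+N).
\end{equation}

\emph{The resampling step.} Append to $\Phi$ a resampling step of length $r$. Write
$h_r=\rho_*\circ\Phi\circ\Psi_r$ and $Z_r(z)=\int h_r(x+z)\,d\mu(x)$. With $z=\sqrt rG$ we have
$N(r)=\EE_0\,Z_r(z)\log Z_r(z)$ and $m=m(z)=\nabla\log Z_r(z)$. It\^o's formula gives
$$
dh_r=\ip{\nabla h_r}{dW}+\big(\tfrac12\Delta h_r-\ip{\nabla V_r}{\nabla h_r}\big)\,dr ,
$$
while the law of $z$ evolves by $\frac12\Delta$. Adding the two contributions, with $x\sim\mu$,
$$
N'(r)=\EE|m|^2-\EE_0\big[\log Z_r(z)\;\delta_r\nabla h_r(x+z)\big].
$$
Given $x+z=y$, the vector $z$ is distributed as $y-\Psi'(y)$, where $\Psi'$ is an independent copy
of $\Psi_r$. Integration by parts in $y$ turns the last expectation into
$$
\EE_0\int\ip{(\Id-\nabla\Psi'(y))\nabla h_r(y)}{m(y-\Psi'(y))}\,d\mu_r(y).
$$
The matrix $\nabla\Psi'(y)$ is a contraction with mean $\Id-r\nabla^2V_r(y)$. It follows that
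$\EE_0|(\Id-\nabla\Psi'(y))v|^2\le2r\ip{\nabla^2V_r(y)v}v$ for each $v$. By Cauchy--Schwarz, for
any $\eta>0$,
$$
N'(r)\le\EE|m|^2+\big(r\,\LL'(r)\,\EE|m|^2\big)^{1/2}\le(1+r/\eta)\,\EE|m|^2+\eta\,\LL'(r).
$$
Integrate, and take $\eta$ to be a small constant, so that Lemma \ref{lem:deficit} absorbs the term
$\eta\LL(r)$. Then (\ref{eqn:mean2}) and Gronwall's lemma give
$N(r_0)\le C(r_0)(N(0)+\varepsilon)$.

Merging consecutive diffusion steps leaves at most three steps. So
$N\le C(r_0)T_2\varepsilon$. By Lemma \ref{lem:deficit} and (\ref{eqn:rotation}), the quantity in
the lemma is at most $C(r_0)T_2^2\varepsilon/s=C(r_0)\,p/\sqrt{\log p}$.
\end{proof}

It remains to replace the score by a Lipschitz map, and to allow for a displacement. Both follow
from the fact that a gradient flow of a convex functional is nearly straight when its speed is
nearly constant. Write $W_2$ for the quadratic Wasserstein distance, and identify densities with
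measures. We need three standard facts \cite{AGS}:
\begin{gather}
W_2(P_t\rho,P_{t'}\rho)\le\int_t^{t'}\!\sqrt{I(P_u\rho)}\,du,\qquad
H(P_t\rho)\le H(\rho')+\frac{W_2(\rho,\rho')^2}{2t},\label{eqn:evi}\\
H(\rho)-H(\rho')\le\EE\ip{\nabla\log\rho(X)}{X-X'}\le W_2(\rho,\rho')\sqrt{I(\rho)},\label{eqn:hwi}
\end{gather}
where $(X,X')$ is the optimal coupling of $\rho$ and $\rho'$.

\begin{lemma}\label{lem:straight}
Let $\rho$ be a density with $I=I(\rho)<\infty$. For $\tau>0$ and $D\ge0$ put
$$
E=I-I(P_{6\tau}\rho)+D\sqrt I/\tau+D^2/\tau^2 .
$$
For each $T\in[3\tau,4\tau]$ there is a $1/\tau$-Lipschitz map $\Gamma_T$ with the following
property. Let $\tilde\rho_t$ be the density of the diffusion started from any law within
$W_2$-distance $D$ of $\rho$. Then, for an absolute constant $C$,
$$
\int|\nabla\log\tilde\rho_T-\Gamma_T|^2\,\tilde\rho_T\,d\mu\le CE,\qquad
I(\tilde\rho_{3\tau})-I(\tilde\rho_{4\tau})\le CE .
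$$
\end{lemma}

\begin{proof}
Let $\rho_t=P_t\rho$, so that $W_2(\rho_t,\tilde\rho_t)\le D$. For $t\in[\tau,6\tau]$ and
$0<u\le\tau$, the inequalities (\ref{eqn:hwi}) and (\ref{eqn:evi}) give
$$
H(\rho_t)-D\sqrt I\le H(\tilde\rho_t)\le H(\rho_{t-u})+D^2/2u\le H(\rho_t)+uI+D^2/2u .
$$
Optimizing over $u$ shows that $H(\tilde\rho_t)=H(\rho)-tI+O(\tau E)$ on $[\tau,6\tau]$. This
function of $t$ is convex, so $I(\tilde\rho_t)=I+O(E)$ on $[2\tau,5\tau]$. The second claim
follows.

Let $x\sim\tilde\rho_T$, and couple it optimally to each of $x_\pm\sim\tilde\rho_{T\pm\tau}$. By
(\ref{eqn:evi}), $\EE|x-x_\pm|^2\le\tau^2(I+CE)$. By (\ref{eqn:hwi}),
$\EE\ip{\nabla\log\tilde\rho_T(x)}{x-x_+}\ge\tau(I-CE)$. Hence
\begin{equation}\label{eqn:velocity}
\EE|\tau\nabla\log\tilde\rho_T(x)-(x-x_+)|^2\le C\tau^2E .
\end{equation}
Choose $y_\pm\sim\rho_{T\pm\tau}$ within $L^2$-distance $D$ of $x_\pm$. By (\ref{eqn:hwi}) and the
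parallelogram law,
$$
4\tau^2(I-2E)\le W_2(\rho_{T-\tau},\rho_{T+\tau})^2\le\EE|y_--y_+|^2
\le4\tau^2(I+CE)-\EE|x_-+x_+-2x|^2 .
$$
So $\EE|x_-+x_+-2x|^2\le C\tau^2E$, and the cost of the coupling $(y_-,y_+)$ is within $C\tau^2E$
of optimal.

We finish with Minty's parametrization. Let $\beta$ be the convex Brenier potential from
$\rho_{T-\tau}$ to $\rho_{T+\tau}$, and let $\Pi=(\Id+\partial\beta)^{-1}$. The subgradient
inequalities for $\beta$ and its Legendre transform $\beta^*$ give
$$
|y_--\Pi(y_-+y_+)|^2\le\beta(y_-)+\beta^*(y_+)-\ip{y_-}{y_+}.
$$
The mean of the right side is half of the excess cost. As $\Pi$ is $1$-Lipschitz, it follows that
$\EE|\Pi(2x)-x-(x-x_+)|^2\le C\tau^2E$. Put $\Gamma_T(x)=(\Pi(2x)-x)/\tau$. This map does not
depend on $\tilde\rho$, and it is $1/\tau$-Lipschitz because $2\Pi-\Id$ is $1$-Lipschitz. Now use
(\ref{eqn:velocity}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:curvature}]
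In this proof $\tau<1$ is fixed at the end, and constants do not depend on $\tau$ or $r_0$. Write
$\xi_0=\xi(X_0)$.

Apply Lemma \ref{lem:straight} to $\rho_*$ with $D=0$. By Lemma \ref{lem:deficit},
$E\le C(\tau p+1)$. Let $\hat X$ be the position of the diffusion from $X_0$ at time $3\tau$. Then
(\ref{eqn:score}) and Lemma \ref{lem:survival} give
$\EE|\Gamma_{3\tau}(\hat X)-\xi_0|^2\le C\tau p+o(p)$. Define
$$
F=P_{3\tau}\big(\pi(\Gamma_{3\tau}/\sqrt p)\big),\qquad
K=\frac s\tau\int_{3\tau}^{4\tau}P_T(\nabla^2V)\,dT .
$$
By (\ref{eqn:gradient}), $F$ is $1/(\tau\sqrt p)$-Lipschitz and $|\nabla F|^2\le1/(6\tau)$. By
Jensen's inequality,
\begin{equation}\label{eqn:F}
\EE|F(X_0)-\pi(\xi_0/\sqrt p)|^2\le C\tau+o(1).
\end{equation}
So $\EE|F(X_0)|^2\ge c_0$ for small $\tau$, by Lemma \ref{lem:extremal}(b). The bound on
$\int K\,d\mu$ is (\ref{eqn:mu}).

Now let $\Phi$ consist of a diffusion step of length $T_1$, a resampling step of length $r_0$, and a
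diffusion step of length $T_2$. Its endpoint $X'$ satisfies
$\EE\,\varphi(X^{(r_0)},F(X_0))=\EE\,\varphi_0(X',F(X_0))$. Choose measurably a maximizing $z$ in
the definition of $\varphi_0(X',F(X_0))$. Then $|z|\le D$, where $D=\tau^2\sqrt p$. Run the
diffusion from $X'$ and from $X'+z$ with the same fresh Brownian motion, and call the paths $X'_T$
and $\tilde X_T$. Let $\xi_T$ and $\tilde\xi_T$ be the scores of their laws given $\Phi$.

Apply Lemma \ref{lem:straight} to $\rho^\Phi$, conditionally on $\Phi$. Lemmas \ref{lem:deficit}
and \ref{lem:survival} give $\EE E\le C\tau p+o(p)$. For $T\in[3\tau,4\tau]$ consider the sequence
$$
\tilde\xi_T(\tilde X_T),\qquad\Gamma_T(\tilde X_T),\qquad\Gamma_T(X'_T),\qquad
\xi_T(X'_T),\qquad g,\qquad\xi_0\ ,
$$
where $g$ is taken after the extra diffusion step of length $T$. Consecutive terms differ by at
most $C\tau p+o(p)$ in mean square. The reasons are, in order, Lemma \ref{lem:straight}, the bound
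$|\tilde X_T-X'_T|\le D$, Lemma \ref{lem:straight} again, (\ref{eqn:score}), and Lemma
\ref{lem:survival}. Since $s\nabla^2V\preceq\Id$, we get
\begin{align*}
\EE\ip{K(X'+z)\xi_0}{\xi_0}
&=\frac s\tau\int_{3\tau}^{4\tau}\EE\ip{\nabla^2V(\tilde X_T)\xi_0}{\xi_0}\,dT\\
&\le\frac{2s}\tau\int_{3\tau}^{4\tau}\EE\ip{\nabla^2V\,\tilde\xi_T}{\tilde\xi_T}(\tilde X_T)\,dT
+C\tau p+o(p).
\end{align*}
By (\ref{eqn:score}) and the second claim of Lemma \ref{lem:straight}, the last integral is at most
$C\,\EE E$. Since $s=o(1)$, the whole expression is at most $C\tau p+o(p)$. With (\ref{eqn:F}) this
gives $\EE\,\varphi_0(X',F(X_0))\le C\tau+o(1)$. A small constant $\tau$ completes the proof.
\end{proof}

\section{Bounding the Divergence}\label{sec:divergence}

The idea is that $\Theta(Y_r,F(X_0))$ is very nearly a function of $Y_r$ alone. The large vector
$\xi(X_0)$ can then be averaged given $Y_r$, and by Lemma \ref{lem:extremal}(c) little of it
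remains.

\begin{proof}[Proof of Theorem \ref{thm:divergence}]
Write $Y=Y_r$ and $\theta=\Theta(Y,F(X_0))$. Let $\Psi$ be the composition of a diffusion step of
length $T_1$ with $\Psi_r$. As in Section \ref{sec:curvature}, the pair $(X_0,Y)$ is obtained by
taking $Y\sim\mu_r$, setting $X_0=\Psi(Y)$, and weighting by $\rho_*(X_0)$. Let
$g=\nabla\Psi(Y)^T\xi(X_0)$. Integration by parts in $Y$ gives
$$
\EE\,\delta_r\Theta(Y,F(X_0))=\EE\ip g\theta+\EE\tr(\nabla_v\Theta\;\nabla F\;\nabla\Psi).
$$
The last term is at most $CB$ in absolute value. We have $\EE|g|^2\le Cp$. Also, $\EE[g\mid Y]$ is
the score of the law of $Y$ relative to $\mu_r$. This score is a conditional mean of a contraction
of the score of $P_{T_1}\rho_*$, so its mean square is at most $C$ by Lemma
\ref{lem:extremal}(c). Therefore
$$
|\EE\ip g\theta|\le CA+C\sqrt p\,\big(\EE\Var(\theta\mid Y)\big)^{1/2}.
$$
It suffices to find a function $\chi$ with
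\begin{equation}\label{eqn:decouple}
\|\theta-\chi(Y)\|_2\le C\big(B/\sqrt p+Ae^{-c\sqrt r}\big).
\end{equation}

First, the pair $(X_0,X_1)$ satisfies a Poincar\'e inequality,
\begin{equation}\label{eqn:joint}
\Var h(X_0,X_1)\le C_1\,\EE\big(|\nabla_0h|^2+|\nabla_1h|^2\big),
\end{equation}
where $\nabla_0$ and $\nabla_1$ act on the two arguments. Indeed, by (\ref{eqn:gradient}), the
variance given $X_0$ is at most $2T_1\EE[|\nabla_1h|^2\mid X_0]$, and the gradient of
$\EE[h\mid X_0]$ has length at most $\EE[|\nabla_0h|+|\nabla_1h|\mid X_0]$. Now use Lemma
\ref{lem:extremal}(a).

Regard $\theta=\Theta(X_1+\sqrt rG,F(X_0))$ as a function of $(X_0,X_1,G)$, and expand it in
Hermite polynomials of $G$. Let $\theta_j$ be its part of degree $j$, and put
$\ell=\lfloor r/(4C_1)\rfloor-1$. By hypothesis,
$$
\sum_jj(j-1)\cdots(j-k+1)\,\|\theta_j\|_2^2=\|\nabla_G^k\theta\|_2^2\le A^2((k+1)!)^2 .
$$
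Taking $k+1=\lfloor\sqrt{\ell/2}/e\rfloor$ gives
$\|\theta_{>\ell}\|_2\le Ae^{-k}\le CAe^{-c\sqrt r}$.

The vector $X_1$ has all moments. On polynomials of degree at most $\ell$, the map
$\chi\mapsto\EE\,\chi(X_1+\sqrt r\,\cdot\,)$ is triangular with non-zero diagonal, hence invertible.
So there is an $\RR^n$-valued polynomial $\chi$ of degree at most $\ell$ such that
$$
h=\theta_{\le\ell}-\chi(X_1+\sqrt rG)
$$
has mean zero over $(X_0,X_1)$ for every value of $G$. Since $F$ is $C/\sqrt p$-Lipschitz,
$$
\|\nabla_0h\|_2\le\|\nabla_0\theta\|_2\le CB/\sqrt p .
$$
On both $\theta$ and $\chi(X_1+\sqrt rG)$, the operator $\nabla_1$ acts as $\nabla_G/\sqrt r$. Hence
$\nabla_1h=\nabla_G(h+\theta_{\ell+1})/\sqrt r$. As $h$ has degree at most $\ell$ in $G$,
$$
\|\nabla_1h\|_2^2\le\frac{\ell+1}r\big(\|h\|_2^2+\|\theta_{\ell+1}\|_2^2\big)
\le\frac1{4C_1}\big(\|h\|_2^2+\|\theta_{>\ell}\|_2^2\big).
$$
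Apply (\ref{eqn:joint}) for each value of $G$ and absorb the term $\|h\|_2^2$. This gives
$\|h\|_2\le CB/\sqrt p+\|\theta_{>\ell}\|_2$, and (\ref{eqn:decouple}) follows.
\end{proof}

\begin{lemma}\label{lem:appell}
Inequality (\ref{eqn:appell}) holds.
\end{lemma}

\begin{proof}
We may take $h$ scalar. Define the tensor valued Appell polynomials $\mathcal A_k$ of $\mu_{r,y}$ by
$$
e^{\ip zx}\Big/\int e^{\ip z\cdot}\,d\mu_{r,y}=\sum_k\ip{z^{\otimes k}}{\mathcal A_k(x)}/k!\ .
$$
The left side is the density of $\mu_{r,y+rz}$ with respect to $\mu_{r,y}$. So
$\nabla^kQ_rh(y)=r^{-k}\int h\,\mathcal A_k\,d\mu_{r,y}$. For a symmetric tensor $T$, the polynomial
$\ip T{\mathcal A_k}$ and its derivatives of order less than $k$ have mean zero, and its $k$-th
derivative is $k!\,T$. Applying the Poincar\'e inequality $k$ times bounds its $L^2(\mu_{r,y})$ norm
by $k!\,r^{k/2}|T|$. The lemma follows by Cauchy--Schwarz.
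\end{proof}

\section{The Uniform Distribution}\label{sec:uniform}

For the uniform measure, the diameter bound of \cite{Mon} improves to a power law once the set has
measure below $2^{-n}$. The same happens here.

\begin{corollary}
In Theorem \ref{thm:main}, let $\mu$ be uniform on a convex body in $\RR^n$, with $n\ge2$. If
$x=\mu(S)\le2^{-n}$, then
$$
\mu^+(S)\ge c_a\,\kappa\,\frac{n^a}{\log^6n}\;x^{1-1/n}.
$$
\end{corollary}

\begin{proof}
Let $\mathcal I(x)$ be the infimum of $\mu^+(S)$ over sets of measure $x$. For a convex body,
$\mathcal I^{\,n/(n-1)}$ is concave \cite{Kuw,Mil09}, so $\mathcal I(x)/x^{1-1/n}$ is non-increasing.
Apply Theorem \ref{thm:main} at $x=2^{-n}$.
\end{proof}

\begin{example}
Let $1<\alpha<2$, and let $\mu$ be uniform on the $\ell_\alpha^n$ ball of radius $n^{1/\alpha}$.
Using the special structure of this body, Sodin \cite{Sod} proved that
$\mu^+(S)\ge c\,x\log^{1-1/\alpha}(1/x)$. Coordinate half-spaces show that this order is correct
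for $x\ge2^{-n}$. Theorem \ref{thm:main} gives the same bound, up to the power of $\log\log(1/x)$,
for every convex body whose half-spaces satisfy it.
\end{example}

\section{Remarks}

We do not expect the logarithmic loss to be necessary. It arises because Theorem
\ref{thm:divergence} needs noise of variance $\log^2p$ to remove a factor $\sqrt p$. The direction
$F$ must stay flat for longer than this, and Lemma \ref{lem:survival} guarantees that only when
$R(p)/\sigma(p)$ exceeds a power of $\log p$.

The restriction $\gamma_1<1$ enters through (\ref{eqn:high}), which keeps the extremal measure from
escaping to much smaller sets. It excludes majorants of nearly linear growth, and the conjecture of
\cite{LW} would require a way to handle these.

Finally, the diameter bound of \cite{Mon} holds in every norm, whereas our argument is tied to a
Euclidean one. The maps of Section \ref{sec:curvature} are Euclidean contractions, and they need not
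contract any other norm.

\begin{thebibliography}{99}

\bibitem{AGS} L. Ambrosio, N. Gigli and G. Savar\'e. \emph{Gradient Flows in Metric Spaces and in the
Space of Probability Measures}. Birkh\"auser, 2nd edition, 2008.

\bibitem{BGL} D. Bakry, I. Gentil and M. Ledoux. \emph{Analysis and Geometry of Markov Diffusion
Operators}. Springer, 2014.

\bibitem{BK} K. Balasubramanian and S. Kasiviswanathan. A dimension-free bound on the Poincar\'e
constant of isotropic log-concave measures. arXiv:2610.07728, 2026.

\bibitem{Biz} P. Bizeul. On the log-Sobolev constant of log-concave measures. arXiv:2306.12997.

\bibitem{BKL} P. Bizeul, B. Klartag and J. Lehec. Presenting a proof of the
Kannan--Lov\'asz--Simonovits conjecture. arXiv:2610.05474, 2026.

\bibitem{DF} M. Dyer and A. Frieze. Computing the volume of convex bodies: a case where randomness
provably helps. \emph{Proc. Sympos. Appl. Math.} 44, 1991.

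\bibitem{Eld} R. Eldan. Thin shell implies spectral gap up to polylog via a stochastic localization
scheme. \emph{Geom. Funct. Anal.} 23, 2013.

\bibitem{KLS} R. Kannan, L. Lov\'asz and M. Simonovits. Isoperimetric problems for convex bodies and a
localization lemma. \emph{Discrete Comput. Geom.} 13, 1995.

\bibitem{KP} B. Klartag and E. Putterman. Spectral monotonicity under Gaussian convolution.
\emph{Ann. Fac. Sci. Toulouse Math.} 32, 2023.

\bibitem{Kun} H. Kunita. \emph{Stochastic Flows and Stochastic Differential Equations}. Cambridge
University Press, 1990.

\bibitem{Kuw} E. Kuwert. Note on the isoperimetric profile of a convex body. In \emph{Geometric
Analysis and Nonlinear Partial Differential Equations}. Springer, 2003.

\bibitem{LO} R. Lata\l{}a and K. Oleszkiewicz. Between Sobolev and Poincar\'e. \emph{Lecture Notes in
Math.} 1745, 2000.

\bibitem{LW} R. Lata\l{}a and J. O. Wojtaszczyk. On the infimum convolution inequality.
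\emph{Studia Math.} 189, 2008.

\bibitem{LV} Y. T. Lee and S. Vempala. Eldan's stochastic localization and the KLS conjecture:
isoperimetry, concentration and mixing. \emph{Ann. of Math.} 199, 2024.

\bibitem{Leh} J. Lehec. Representation formula for the entropy and functional inequalities.
\emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 49, 2013.

\bibitem{LS} L. Lov\'asz and M. Simonovits. Random walks in a convex body and an improved volume
algorithm. \emph{Random Structures Algorithms} 4, 1993.

\bibitem{Mil09} E. Milman. On the role of convexity in isoperimetry, spectral gap and concentration.
\emph{Invent. Math.} 177, 2009.

\bibitem{Mil10} E. Milman. Isoperimetric and concentration inequalities: equivalence under curvature
lower bound. \emph{Duke Math. J.} 154, 2010.

\bibitem{Mon} R. Montenegro. A sharp isoperimetric bound for convex bodies. arXiv preprint, 2004.

\bibitem{OAI} OpenAI. A dimension-free logarithmic Sobolev inequality for subgaussian log-concave
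measures. Preprint, github.com/openai/math, 2026.

\bibitem{Pao} G. Paouris. Concentration of mass on convex bodies. \emph{Geom. Funct. Anal.} 16, 2006.

\bibitem{Rot} O. Rothaus. Diffusion on compact Riemannian manifolds and logarithmic Sobolev
inequalities. \emph{J. Funct. Anal.} 42, 1981.

\bibitem{Sod} S. Sodin. An isoperimetric inequality on the $\ell_p$ balls. \emph{Ann. Inst. H.
Poincar\'e Probab. Statist.} 44, 2008.

\bibitem{SZ} Song and Zhang. An $O(1)$ bound for the KLS constant. arXiv:2610.01447, 2026.

\bibitem{Zha} H. Zhang. Weak and strong moments of log-concave measures. arXiv:2611.18867, 2026.

\end{thebibliography}

\end{document}
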